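\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\XX}{\check{X}}
\newcommand{\W}{\mathcal{W}_q}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\se}{\mathsf{s}}
\newcommand{\hMA}{\widehat{M}_A}
\newcommand{\hMB}{\widehat{M}_B}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\Eu}{\operatorname{Eu}}
\newcommand{\nh}{\nabla_{\hbar\partial_\hbar}}
\newcommand{\ngr}{\nabla_{\mathrm{gr}}}

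\title[Landau-Ginzburg models for flag bundles]{On Landau-Ginzburg models for quadric bundles and flag bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the mirror theorem for quadrics and flag varieties to families. Let $G$ be a semisimple group of any type, and let $\cX\to Y$ be the $G/P$-bundle associated to any principal $G$-bundle on any smooth projective variety. On Rietsch's mirror of $G/P$ we define a superpotential with values in the cohomology of $Y$. We prove that the big Dubrovin connection of $\cX$, completed in $\hbar$, is the Gauss-Manin system of this superpotential with coefficients in the Dubrovin connection of $Y$. No splitting, positivity or semisimplicity is assumed. For split bundles of a simply connected group the theorem holds without completion, and an example shows that in general the completion cannot be removed.
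\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A mirror theorem for a Fano manifold $X$ identifies two modules with flat connection. The first is the Dubrovin connection $M_A$, built from the genus zero Gromov-Witten invariants of $X$. The second is the Gauss-Manin system $M_B$ of a Landau-Ginzburg (LG) model $(\XX,\W)$. For an even-dimensional quadric, Pech, Rietsch and Williams \cite{PRW} constructed an embedding $M_A\to M_B$ which takes the Schubert classes to the Pl\"ucker coordinates of a dual quadric. They conjectured that it is bijective. This is now known, and so is its analogue for every flag variety $G/P$.

In this paper the quadric, or the flag variety, moves in a family. The base is an arbitrary smooth projective variety and need not have a mirror. We therefore pass to the mirror along the fibres only, and keep the Dubrovin connection of the base as a system of coefficients. The resulting Gauss-Manin system computes the whole big Dubrovin connection of the total space, in all curve classes and with all insertions.

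\subsection{Overview of earlier mirror theorems}

\subsubsection*{Quadrics}
The conjecture of \cite{PRW} was proved by Lam and Templier \cite{LT}, who treated all minuscule flag varieties. Hu \cite{Hu} proved a mirror theorem for the big quantum cohomology of a quadric.

\subsubsection*{Flag varieties}
Rietsch \cite{Rie} defined an LG model for every $G/P$. For quadrics it is isomorphic to the canonical model of \cite{PRW}. Chow \cite{Chow} proved the equivariant mirror theorem for Rietsch's model in all types. Hinault, Li, Yu, Zhang and Zhang \cite{HLYZZ} extended it to big quantum cohomology, and Li, Liu, Yu and Zhang \cite{LLYZ} deduced generic semisimplicity.

\subsubsection*{Bundles}
Mirror theorems for bundles have mostly been formulated through $I$-functions. Brown \cite{Brown} treated split toric bundles and Oh \cite{Oh} split partial flag bundles. Non-split vector bundles were reached by Iritani and Koto \cite{IK} for projective bundles, by Koto \cite{Koto} for toric bundles, and by Ciocan-Fontanine and Koto \cite{CFK} for partial flag bundles. These works present the fibre as a GIT quotient of a vector space. They do not cover general orthogonal, symplectic or exceptional structure groups, or bundles which are not Zariski locally trivial.

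\subsection{The LG model of a flag bundle}

Let $G$ be a semisimple group of adjoint type, with maximal torus $T$ and Weyl group $W$, and let $X=G/P$ have dimension $N$. Let $E$ be a principal $G$-bundle, locally trivial in the \'etale topology, on a connected smooth complex projective variety $Y$. We put
\[
\cX=E/P,\qquad H=H^*(Y,\C).
\]
Two invariants of $E$ will enter. One is the characteristic homomorphism $f\mapsto f(E)$ from $H_G^*(\mathrm{pt})=\C[\lambda]^W$ to $H$. The other is the obstruction $w\in H^2(Y,\pi_1(G))$ to lifting $E$ to the simply connected group.

Fix any nonzero values $q$ of the quantum parameters of $X$, together with logarithms. Let $(\XX,\W)$ be Rietsch's mirror of $X$, and let $\W+\langle\lambda,\log\gamma\rangle$ be its equivariant superpotential (see Section~\ref{s:fibre}). Choose regular functions $p_i$ on $\XX$ which form a basis of the Jacobi ring. For a quadric one can take the Pl\"ucker coordinates.

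We would like to substitute the Chern roots of $E$ for $\lambda$, but these are not classes on $Y$. The following normal form removes the difficulty.

\begin{prop}\label{p:normal}
On the formal neighbourhood of the critical points of $\W$, a change of coordinates depending formally on $\lambda$ transforms $\W+\langle\lambda,\log\gamma\rangle$ into $\W+\sum_i\kappa_i(\lambda)p_i$, where the power series $\kappa_i$ are $W$-invariant and vanish at $0$.
\end{prop}

The \emph{superpotential of $\cX$} is the $H$-valued function
\begin{equation}\label{e:W}
\bW=\W+\sum_i\big(\kappa_i(E)+t_i\big)\,p_i
\end{equation}
on $\XX$, where the $t_i\in H$ are formal parameters. Since $H$ is the parameter space of the Dubrovin connection of $Y$, we can pull that connection back along $\bW$ and take its de Rham cohomology. Near a critical point $c$ we first rescale the Novikov variables $Q$ of $Y$ by
\begin{equation}\label{e:chi}
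Q^\beta\longmapsto\chi_c(\beta)Q^\beta,\qquad \chi_c(\beta)=\se_{w(\beta)}(c).
\end{equation}
Here $\se$ is the Seidel representation of $\pi_1(G)$ in the quantum cohomology of $X$, that is, in the Jacobi ring of $\W$. The result is a module $\hMB$, defined precisely in Definition~\ref{d:MB}.

\subsection{The mirror theorem for flag bundles}

Let $M_A=H^*(\cX)[\hbar][[Q,\tau]]$ be the big Dubrovin connection of $\cX$, and $\hMA$ its $\hbar$-adic completion.

\begin{theorem}\label{t:main}
For all $G$, $P$, $Y$, $E$ and $q$ there are an invertible formal change of variables $t=\varsigma(Q,\tau)$, with $\varsigma(0,0)=0$, and an isomorphism
\[
\Psi:\hMA\longrightarrow\varsigma^*\hMB
\]
which commutes with the connections in the directions of $\tau$, $Q$ and $\hbar$. At $Q=\tau=0$ the map $\Psi$ is the equivariant mirror isomorphism of the fibre, written in the coordinates of Proposition~\ref{p:normal} and evaluated on $E$. This initial value determines $\varsigma$ and $\Psi$.
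\end{theorem}

The theorem of \cite{PRW} is algebraic in $\hbar$, so one should ask whether the completion is needed. We call $E$ \emph{split} if it is induced from a bundle for a Borel subgroup of the simply connected cover of $G$. Its Chern roots then form an integral class $\delta\in H^2(Y)$ with values in the coroot lattice, and we can use the superpotential
\begin{equation}\label{e:Wsplit}
\bW=\W+\langle\delta,\log\gamma\rangle+\sum_it_ip_i .
\end{equation}
It has a Gauss-Manin system $M_B$ over $\C[\hbar][[Q,t]]$, defined with algebraic forms on all of $\XX$.

\begin{theorem}\label{t:split}
If $E$ is split, then $M_A\cong\varsigma^*M_B$ as modules with connection over $\C[\hbar][[Q,\tau]]$, for an invertible formal change of variables $\varsigma$.
\end{theorem}

For non-split bundles such a statement is false. In Proposition~\ref{p:nogo} we give a smooth conic bundle whose uncompleted Dubrovin connection does not come from any superpotential of this kind.

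When $Y$ is a point, Theorem~\ref{t:split} is the mirror theorem of \cite{Chow,HLYZZ}. If moreover $X$ is an even quadric, its restriction to $\tau=0$ is the map of \cite{PRW}, up to the normalization of the primitive class. We use the theorem for a single fibre as an input and do not reprove it.

\begin{remark}
Every smooth family of flag varieties has the form $E/P$ after a finite \'etale cover of its base. Rational curves lift to such a cover, so the Dubrovin connection of the family is the invariant part of that of a Galois cover, restricted to invariant parameters. In this sense Theorem~\ref{t:main} applies to all smooth families. We do not treat singular fibres or higher genus.
\end{remark}

\subsection{Applications}

The first application extends the decomposition theorem of \cite{IK} from projective bundles to all Lie types.

\begin{cor}\label{c:decomp}
If the critical points of $\W$ are non-degenerate, then after a formal change of variables $\hMA$ is a direct sum of Dubrovin connections of $Y$. There is one summand for each critical point $c$, with Novikov variables rescaled as in \eqref{e:chi}.
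\end{cor}

For many flag varieties $\W$ has degenerate critical points. The Gauss-Manin system of Theorem~\ref{t:main} is then what replaces the direct sum.

The second application was known for projectivized vector bundles, in all genera, by work of Fan \cite{Fan}.

\begin{cor}\label{c:determined}
The big quantum product of $\cX$ is determined by that of $Y$, the fibre $G/P$, the rational characteristic classes of $E$, and the class $w$.
\end{cor}

\subsection{Outline of the proof}

The argument has three steps.
\begin{itemize}
\item Modulo $Q$, the theorem is a statement about the equivariant theory of the fibre. We prove it in Section~\ref{s:fibre}.
\item The invariants of $\cX$ have a leading part, with respect to the degree along $Y$, which is a product of an invariant of $Y$ and an invariant of $X$. This is shown in Section~\ref{s:GW}.
\item A Dubrovin connection admits no non-trivial flat deformation of positive weight. So at a semisimple point of the fibre theory, the leading part determines each of the two connections (Section~\ref{s:rigid}). We compare them in Section~\ref{s:proof}.
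\end{itemize}
The terms beyond the leading part are never computed. For this reason we need no torus action on $\cX$. Section~\ref{s:alg} is about the uncompleted connections.

\section{The A-model and B-model connections of a flag bundle}

Cohomology has complex coefficients, and $\deg$ is half the cohomological degree. Coordinates dual to odd classes are odd variables, and commutators are graded. We write $\C[[Q]]$ for the Novikov ring of $Y$. For $\xi\in H^2(Y)$ we set $\partial_\xi Q^\beta=(\xi\cdot\beta)Q^\beta$.

\subsection{The A-model}

Let $Z$ be $Y$ or $\cX$, and let $\tau=\sum\tau^a\phi_a\in H^*(Z)$. The Dubrovin connection is the flat connection
\[
\nabla_{\partial_a}=\frac{\partial}{\partial\tau^a}+\frac1\hbar\,\phi_a\star_\tau,\qquad
\nabla_\xi=\partial_\xi+\frac1\hbar\,\xi\star_\tau,\qquad
\nh=\hbar\partial_\hbar-\frac1\hbar\Eu(\tau)\star_\tau+\mu_Z,
\]
where $\Eu(\tau)=c_1(Z)+(1-\deg)\tau$ and $\mu_Z=\deg-\frac12\dim Z$. This differs from the convention of \cite{PRW} by the constant $\frac12\dim Z$, and we make the same shift on the $B$-side.

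For $Z=Y$, the coefficient of $Q^\beta$ in $\star_\tau$ is $e^{\tau_2\cdot\beta}$, where $\tau_2$ is the $H^2$-component of $\tau$, times a polynomial in the components outside $H^0\oplus H^2$. Hence we may substitute for $\tau$ any even $H$-valued power series whose $H^2$-component has no constant term. For a character $\chi$ of $H_2(Y,\Z)$, let $\nabla^\chi$ be the Dubrovin connection of $Y$ with $Q^\beta$ replaced by $\chi(\beta)Q^\beta$.

Now let $Z=\cX$. Choose a homogeneous basis $\sigma_i$ of $H^*_G(X)$ over $\C[\lambda]^W$. By the Leray-Hirsch theorem, $H^*(\cX)=\bigoplus_iH\sigma_i$. Since $G$ is semisimple,
\begin{equation}\label{e:H2}
H^2_G(\mathrm{pt})=0 .
\end{equation}
So $\log q\in H^2(X)=H^2_G(X)$ defines a class on $\cX$. We weight a curve class $d$ of $\cX$ with image $\beta$ in $Y$ by $q^dQ^\beta$, where $q^d=e^{d\cdot\log q}$. For given $\beta$ and given insertions only finitely many $d$ contribute, because $c_1(\cX)$ is relatively ample. This defines $M_A$. By the divisor equation, the derivatives in $\log q$ are among the derivatives in $\tau$.

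\subsection{The B-model}

The critical points of $\W$ are isolated (Theorem~\ref{t:chow}). Let $\Omega_c^\bullet$ denote the forms on the formal neighbourhood of a critical point $c$. On this neighbourhood, $\star$ denotes the quantum product of $Y$ at the parameter $\bW$ of \eqref{e:W}, rescaled by $\chi_c$.

\begin{defn}\label{d:MB}
We set
\[
\hMB=\bigoplus_c\ (H\otimes\Omega^N_c)[[\hbar,Q,t]]\Big/\big(\hbar d+d\bW\star\big)(H\otimes\Omega_c^{N-1})[[\hbar,Q,t]],
\]
where $d$ is the differential along $\XX$. If $\partial$ is a coordinate vector field in $t$, the Gauss-Manin connection is
\begin{gather*}
\nabla_\partial[\alpha]=\Big[\partial\alpha+\frac1\hbar\,\partial\bW\star\alpha\Big],\qquad
\nabla_\xi[\alpha]=\Big[\partial_\xi\alpha+\frac1\hbar\,\xi\star\alpha\Big],\\
\nh[\alpha]=\Big[\hbar\partial_\hbar\alpha-\frac1\hbar\Eu(\bW)\star\alpha+\Big(\mu_Y-\frac N2\Big)\alpha\Big].
\end{gather*}
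\end{defn}

The connection is well defined and flat because $\bW^*\nabla^{\chi_c}$ is flat. Modulo $\hbar$, $Q$, $t$ and $H^{>0}$, the twisted de Rham complex is the Koszul complex of $d\W$, which is exact below the top degree. It follows that $\hMB$ is free over $\C[[\hbar,Q,t]]$ with basis $[\phi_ap_i\omega]$. Here $\phi_a$ is a basis of $H$ and $\omega$ is a volume form on $\XX$. If $w=0$, the same argument shows that algebraic forms on all of $\XX$ give the same module.

\subsection{Two lemmas on formal connections}

Let $K$ be a field containing $\C$, or the ring $\C[[\lambda]]$. By a \emph{connection over $K$} we mean a finite free $K[[\hbar,Q,\tau]]$-module $M$ with a flat connection in the directions of $\tau$ and $Q$, such that $\hbar\nabla$ preserves $M$ and the operators $\hbar\nabla_\xi$ are nilpotent at $Q=0$. The variables $Q$ may be absent. The \emph{origin} is the locus $Q=\tau=0$, and $M(0)$ is the restriction of $M$ to it.

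For a vector field $v$ in $\tau$, write $v\star$ for the operator $\hbar\nabla_v$ on $M/\hbar M$. We call $M$ \emph{maximal}, with \emph{generator} $m$, if $v\mapsto v\star m$ is bijective. The operators $v\star$ then form a commutative algebra which is its own commutant. Both $\hMA$ and $\hMB$ are maximal, with generators $1$ and $[\omega]$.

The next two lemmas are variants of standard facts, compare \cite{HM,HYZZ}.

\begin{lemma}\label{l:extend}
Let $M$ and $M'$ be maximal, with fixed bases, and let $1$ be a generator of $M$. Let $R:M(0)\to M'(0)$ be an isomorphism commuting with the $\nabla_\xi$, such that $R(1)$ is a generator. Then there is a unique pair $(\varsigma,\Phi)$ such that $\varsigma$ is a substitution vanishing at the origin, $\Phi:M\to\varsigma^*M'$ is a flat map with entries in $K((\hbar))[[Q,\tau]]$, $\Phi(0)=R$, and $\Phi(1)$ has no term in $\hbar^{-1}$. Moreover:
\begin{enumerate}
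\item If $\Phi$ has no pole in $\hbar$, then $\Phi$ and $\varsigma$ are invertible.
\item If the connections extend flatly to the direction $\hbar\partial_\hbar$, or to $\hbar\partial_\hbar+\lambda\partial_\lambda$, and $R$ respects the extension, then so does $\Phi$.
\item If $\Phi$ has no pole at $Q=0$, then its coefficient of $Q^\beta$ has entries in $\hbar^{-k}K[[\hbar,\tau]]$ for some $k=k(\beta)$.
\item If the coefficients of $R$ and of both connections are Laurent polynomials in $\hbar$, then so are those of $\Phi$.
\end{enumerate}
\end{lemma}

We call $(\varsigma,\Phi)$ the \emph{extension} of $R$. Any flat isomorphism without poles is the extension of its value at the origin.

\begin{proof}
Let $\xi$ be ample. For $\beta\ne0$, the sum of $\xi\cdot\beta$ and a nilpotent operator is invertible. So we can solve recursively for a unique flat map $S$ from $M$ to the constant connection $M(0)((\hbar))[[Q,\tau]]$ with $S(0)=1$, and likewise for $S'$. The same recursion shows that a flat map is determined by its value at the origin. Hence
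\[
\Phi=S'(\varsigma)^{-1}R\,S .
\]
Adding to $\varsigma$ a term $v$ of a given order in $(Q,\tau)$ changes the residue of $\Phi(1)$ in that order by $-v\star R(1)$. Since $R(1)$ is a generator, the vanishing of the residue determines $\varsigma$ order by order.

The construction gives (4). In case (1) we have $d\varsigma(v)\star R(1)=R(v\star1)$ at the origin, so $d\varsigma$ is invertible. For (2), the commutator of $\Phi$ with the extra operator is a flat map vanishing at the origin. For (3), apply the recursion in $\beta$ to the equation $\nabla_\xi\Phi=0$, keeping $\tau$ as a parameter.
\end{proof}

\begin{lemma}\label{l:proj}
Let $M$ be maximal and let $e$ be an idempotent vector field. There is a unique flat projector $\Pi_e$ of $M$ which equals $e\star$ modulo $\hbar$. It commutes with $\nh$ when the latter is defined.
\end{lemma}

\begin{proof}
On operators which are off-diagonal for the projector $e\star$, the map $[e\star,-]$ is its own inverse. Suppose that a projector $\Pi\equiv e\star$ commutes with $\hbar\nabla_e$ modulo $\hbar^k$. The commutator is off-diagonal, so conjugation by some $1+\hbar^k\psi$ removes its leading term. In the limit we get $\Pi_e$ commuting with $\nabla_e$.

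For any direction $v$, the operator $\Theta_v=[\nabla_v,\Pi_e]$ is off-diagonal, and flatness gives $[\nabla_e,\Theta_v]=\Theta_{[e,v]}$. Take the lowest power of $\hbar$ occurring in any $\Theta_v$. Its coefficient commutes with $e\star$, so it is zero. Thus all $\Theta_v$ vanish. If $\Pi'$ is another such projector, the same argument applies to the leading terms of $\Pi'(1-\Pi_e)$ and $(1-\Pi')\Pi_e$.
\end{proof}

\section{The Landau-Ginzburg model of the fibre}\label{s:fibre}

\subsection{The equivariant mirror theorem}

Rietsch's mirror \cite{Rie} is a smooth family, over the torus of parameters $q$, of affine varieties $\XX$ of dimension $N$. It lies in a Borel subgroup of the adjoint Langlands dual group. It carries the function $\W$, a fibrewise volume form $\omega$, and the projection $\gamma$ to the maximal torus. We invert $\gamma$ if necessary to get the sign used below.

The total space has a $\C^*$-action for which $\W$ has weight $1$, $q^d$ has weight $c_1(X)\cdot d$, and $\omega$ and $\gamma$ are invariant (see \cite{LT,Chow}). The critical points of $\W$ centralize a principal nilpotent element \cite{Rie}, so $\gamma=1$ at these points. Near them we use the principal branch of $\log\gamma$.

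\begin{theorem}[{\cite[Theorem~1.2]{Chow}}]\label{t:chow}
There is an isomorphism of graded $\C[\lambda,\hbar,q^{\pm1}]$-modules
\[
H^*_T(X)[\hbar,q^{\pm1}]\longrightarrow
\Omega^N[\lambda,\hbar]\big/\big(\hbar d+d\W+\langle\lambda,d\log\gamma\rangle\big)\Omega^{N-1}[\lambda,\hbar],
\]
where $\Omega^\bullet$ denotes the relative algebraic forms on the family. It takes $1$ to $[\omega]$. It takes the small equivariant Dubrovin connection in $q$, defined with the $G$-equivariant divisor classes, to the Gauss-Manin connection. At $\hbar=0$ it is a ring isomorphism onto the Jacobi ring.
\end{theorem}

This is stated in \cite{Chow} for simple groups, and the general case follows by taking products.

\subsection{The universal unfolding}

Let $\cG$ be the module of Definition~\ref{d:MB} when $Y$ is a point. It is the completed Gauss-Manin system of $\W+\sum t_ip_i$, with scalar parameters $t_i$. Let $\Sigma=\bigsqcup_c\Sigma_c$ be the relative critical scheme of this unfolding. It is finite and flat over $\C[[t]]$.

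Since the $p_i$ span the Jacobi ring, the covectors $dp_i(c)$ and the image of the Hessian of $\W$ span $T_c^*\XX$. So each $\cO(\Sigma_c)$ is a regular local ring, and in particular a domain. It follows, as in \cite{LLYZ}, that the generic member of the unfolding has only non-degenerate critical points.

\begin{lemma}\label{l:end}
A flat endomorphism of $\cG[\hbar^{-1}]$ is multiplication by a scalar in $\C((\hbar))$ on each summand $\cG_c$.
\end{lemma}

\begin{proof}
The leading coefficient in $\hbar$ commutes with all $v\star$, so it is multiplication by some $g\in\cO(\Sigma)$. The traces of the powers of a flat endomorphism are independent of $t$. Hence $g$ is algebraic over $\C$, and so it is constant on each $\Sigma_c$. Subtract these constants and repeat.
\end{proof}

We also use the versality of the unfolding. Every function on the formal neighbourhood of the critical points is the sum of a linear combination of the $p_i$ and an element of the Jacobian ideal. So, order by order, any formal deformation of $\W$ can be brought into the form $\W+\sum\varsigma_ip_i$ by a change of coordinates. Such a change identifies the Gauss-Manin systems. A normal form chosen over a coordinate subspace of the parameters extends to all the parameters.

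\subsection{Weyl group invariance}

Let $M_T$ be the big $T$-equivariant Dubrovin connection of $X$ at $q$, with parameter $s=\sum s^i\sigma_i$. We view it as a connection over $\C[[\lambda]]$. Both $M_T$ and any $\lambda$-dependent pull-back of $\cG$ carry the operator
\[
\ngr=\nabla_{\hbar\partial_\hbar+\lambda\partial_\lambda}.
\]
On $M_T$ it is given by the formula for $\nh$, with $\deg$ acting on $\lambda$ as well.

\begin{prop}\label{p:vertical}
There is a unique pair, consisting of a substitution $t=\varsigma(\lambda,s)$ with $\varsigma(0,0)=0$ and a flat isomorphism $\Phi:M_T\to\varsigma^*\cG$, such that
\begin{enumerate}
\item at $\lambda=s=0$ the map $\Phi$ is that of Theorem~\ref{t:chow};
\item $\Phi$ commutes with $\ngr$;
\item $\sum_i\varsigma_i(\lambda,0)p_i(c)=O(\lambda^2)$ for every critical point $c$.
\end{enumerate}
The pair is $W$-invariant, and the series $\kappa_i=\varsigma_i(\lambda,0)$ satisfy Proposition~\ref{p:normal}.
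\end{prop}

\begin{proof}
\emph{The small locus.} First let $s\in H^2(X)$. After a formal trivialization of the family, $\mathcal W_{qe^s}+\langle\lambda,\log\gamma\rangle$ is a deformation of $\W$. We define $\varsigma$ by putting it in normal form. Theorem~\ref{t:chow}, followed by restriction to the formal neighbourhood and the change of coordinates, gives a flat map $\Phi$. It is an isomorphism, since it is one modulo $(\hbar,\lambda,s)$.

On both sides of Theorem~\ref{t:chow}, $\ngr+N/2$ is the grading operator minus the covariant derivative in the direction $c_1(X)$. On the $B$-side one sees this by lifting that direction to the generator of the $\C^*$-action. This gives (2). The linear term of $\sum\varsigma_i(\lambda,0)p_i$ equals $\langle\lambda,\log\gamma\rangle$ modulo the Jacobian ideal, which gives (3).

\emph{The big locus.} Here we follow the idea of \cite{HLYZZ}. Centre $\cG$ at $t=\varsigma(\lambda,0)$ and take the extension of $\Phi|_{s=0}$ given by Lemma~\ref{l:extend}. It agrees with the pair above on the small locus, and it satisfies (2). We must show that it has no pole.

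Let $I$ be the ideal of the small locus, and suppose $\Phi$ has no pole modulo $I^k$, where $k\ge1$. By flatness, $\hbar\,\partial\Phi/\partial s^i$ has no pole modulo $I^k$ for all $i$. So the polar part of $\Phi$ modulo $I^{k+1}$ is $\hbar^{-1}\Theta$, with $\Theta$ independent of $\hbar$. Flatness in a divisor direction $v$ gives
\[
\Theta\circ(v\star)=(d\varsigma(v)\star)\circ\Theta .
\]
As $\Theta(1)=0$, the map $\Theta$ kills the subalgebra generated by the divisors.

This subalgebra has full rank over $\C[[\lambda]]$. Indeed it has full rank for the cup product, by localization. The determinant which expresses this is homogeneous in $(\lambda,q)$, so at our fixed $q$ its part of top degree in $\lambda$ is nonzero. Hence $\Theta=0$.

\emph{Uniqueness.} Two pairs $(\varsigma,\Phi)$ and $(\varsigma',\Phi')$ agree at $\lambda=0$ by Lemma~\ref{l:extend}. Suppose they first differ in degree $k\geq1$ in $\lambda$. Compose $\Phi'\Phi^{-1}$ with the parallel transport in $\cG$ from $\varsigma'$ to $\varsigma$, and let $\psi$ be the degree $k$ part of the result. Then $\psi$ is a flat endomorphism which commutes with $\ngr$. It has at most a simple pole, with residue $v\star$, where $v$ is the degree $k$ part of $\varsigma'-\varsigma$.

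By Lemma~\ref{l:end}, $\psi$ is a scalar on each $\cG_c$, and this scalar is homogeneous of degree $0$ in $(\lambda,\hbar)$. So it vanishes unless $k=1$, in which case it equals $\hbar^{-1}\sum_iv_i(\lambda,0)p_i(c)$. This is zero by (3). Thus $\psi=0$. Then $v=0$, and the pairs agree in degree $k$, a contradiction.

\emph{Invariance.} In the basis $\sigma_i$, the structure constants of $M_T$ lie in $\C[\lambda]^W$. So the action of $W$ on $\lambda$ preserves conditions (1)--(3), and it fixes the unique pair.
\end{proof}

\begin{cor}\label{c:Q0}
Theorem~\ref{t:main} holds at $Q=0$, with an isomorphism which is $H$-linear.
\end{cor}

\begin{proof}
For a class $d$ in the fibre we have $\Mbar_{0,n}(\cX,d)=E\times_G\Mbar_{0,n}(X,d)$, and this is smooth of the expected dimension. So $\hMA|_{Q=0}$ arises from the $G$-equivariant theory of $X$ by evaluating invariant power series on $E$ and letting the $s^i$ take values in $H$. In the same way $\hMB|_{Q=0}$ arises from $\cG$, centred at $\kappa(\lambda)$. We apply this substitution to the invariant pair of Proposition~\ref{p:vertical}. At the origin, $\nh$ acts on both sides by
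\begin{equation}\label{e:origin}
\phi\otimes m\longmapsto\big(\mu_Y-\hbar^{-1}c_1(Y)\big)\phi\otimes m+\phi\otimes\ngr m\qquad(\phi\in H).
\end{equation}
So it is respected there, and hence everywhere by Lemma~\ref{l:extend}(2).
\end{proof}

\section{The Gromov-Witten invariants of a flag bundle}\label{s:GW}

We first fix the normalization of the Seidel elements \cite{Sei}; see \cite{Iri} for their version in big quantum cohomology. For $\nu\in\pi_1(G)$ choose a $G$-bundle $E_\nu$ on $\P^1$ of topological type $\nu$, and let $j:X\to E_\nu/P$ be the inclusion of a fibre. The equivariant classes $s=\sum s^i\sigma_i$ and $\log q$ define classes on $E_\nu/P$. We define $\se_\nu(s)\in H^*(X)[[s]]$ by
\[
\int_X\se_\nu(s)\,a=\sum_{k,d}\frac{q^d}{k!}\,\langle j_*a,s,\dots,s\rangle^{E_\nu/P}_{0,k+1,d},
\]
where $d$ runs over the classes of degree one over $\P^1$. In \eqref{e:chi} we used $\se_\nu=\se_\nu(0)$.

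For a curve class $\beta$ of $Y$ we write
\[
\langle\alpha_1,\dots,\alpha_n\rangle^{\cX}_{\beta,s}=\sum_k\sum_{d\mapsto\beta}\frac{q^d}{k!}\,\langle\alpha_1,\dots,\alpha_n,s,\dots,s\rangle^{\cX}_{0,n+k,d}.
\]

\begin{prop}\label{p:product}
The map $\nu\mapsto\se_\nu(s)$ is a homomorphism to the units of $(H^*(X)[[s]],\star_s)$. Let $n\ge3$, let $a_i\in H^*_G(X)$, and let $\phi_i\in H$ be homogeneous. Put
\[
\varepsilon=\operatorname{vdim}\Mbar_{0,n}(Y,\beta)-\sum_i\deg\phi_i .
\]
Then $\langle\phi_1a_1,\dots,\phi_na_n\rangle^{\cX}_{\beta,s}$ vanishes if $\varepsilon<0$. If $\varepsilon=0$, it equals
\[
\langle\phi_1,\dots,\phi_n\rangle^Y_{0,n,\beta}\ \int_X\se_{w(\beta)}(s)\star_sa_1\star_s\dots\star_sa_n .
\]
\end{prop}

Formulas of this type are due to Hyvrier \cite{Hyv} for Hamiltonian fibrations. See also Manolache's virtual push-forward theorem \cite{Man2}, and the filtration of Leung and Li \cite{LL} for the fibration $G/B\to G/P$. We give a proof of the version we need.

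\begin{proof}
Let $\mathfrak M_n$ be the stack of $n$-pointed prestable curves of genus zero. Let $\mathfrak B_n$ be the stack of such curves $C$ with a $G$-bundle $E_C$. It is smooth over $\mathfrak M_n$, so smooth curves are dense in it, and its connected components are indexed by the topological type $\nu\in\pi_1(G)$.

Let $\mathfrak D$ be the stack of contractions $C'\to C$ of prestable curves, where $C'$ has $n+k$ markings and the first $n$ go to the markings of $C$. The map $\mathfrak D\to\mathfrak M_{n+k}$ is \'etale, and the map $\mathfrak D\to\mathfrak M_n$ is flat. Indeed, after adding markings locally to make $C$ stable, the second map becomes a stabilization morphism; see \cite{Beh1,Beh2}.

Let $\mathfrak X_d$ classify a point of $\mathfrak B_n\times_{\mathfrak M_n}\mathfrak D$ together with a lift of $C'\to C$ to a stable map $C'\to E_C/P$, with prescribed degree $d$ on $H^2_G(X)$. This stack is proper over $\mathfrak B_n$. Over $\mathfrak B_n\times_{\mathfrak M_n}\mathfrak D$ it has a perfect obstruction theory, given by the cohomology of the vertical tangent bundle on $C'$.

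For a Deligne-Mumford stack $Z\to\mathfrak B_n$ we define an operator $\theta$ on the Chow group $A_*(Z)_\C$. We take the flat pull-back to $Z\times_{\mathfrak M_n}\mathfrak D$ and then the virtual pull-back \cite{Man1} to $Z\times_{\mathfrak B_n}\mathfrak X_d$. We cap with the classes $a_1,\dots,a_n,s,\dots,s$ at the markings, which are polynomials in Chern classes. Finally we push forward to $Z$. The operator $\theta$ commutes with proper push-forward, flat pull-back and Gysin maps.

Now take $Z=\Mbar_{0,n}(Y,\beta)$, mapped to $\mathfrak B_n$ by pulling back $E$. Then $Z\times_{\mathfrak B_n}\mathfrak X_d$ is the space of stable maps to $\cX$ of degree $(\beta,d)$. Contracting rational trees does not change the cohomology of the pull-back of $T_Y$. The sequence $0\to T_{\cX/Y}\to T_\cX\to T_Y\to0$ therefore gives a compatible triple of obstruction theories. By the functoriality of virtual pull-backs \cite{Man1}, the two pull-backs take $[Z]^{\mathrm{vir}}$ to the virtual class. So our invariant is a sum of integrals of $\prod\mathrm{ev}_i^*\phi_i$ over the classes $\theta[Z]^{\mathrm{vir}}$, and only the part of $\theta$ of codimension $\varepsilon$ contributes.

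If $Z'$ is integral, then $\theta[Z']$ is a cycle on $Z'$. Hence the parts of negative codimension vanish, and the part of codimension zero multiplies $[Z']$ by a number. By compatibility with Gysin maps, this number is the value of $\theta$ at a general point of $Z'$, and the value at a point is constant along connected smooth curves. So it depends only on $\nu$. Call its generating series, over $k$ and $d$, $\theta_\nu(a_1,\dots,a_n)$.

It remains to compute $\theta_\nu$, and we may choose the curve and the bundle. For $n=1$ we get $\int_X\se_\nu(s)a_1$. For the trivial bundle we get $\theta_0(a_1,\dots,a_n)=\int_Xa_1\star_s\dots\star_sa_n$. On a curve with two components, the splitting axiom gives
\[
\theta_{\nu+\nu'}(a_1,\dots,a_n)=\sum_i\theta_\nu(a_1,\dots,a_l,\sigma_i)\,\theta_{\nu'}(\sigma^i,a_{l+1},\dots,a_n),
\]
where $\sigma^i$ is the dual basis of $H^*(X)$. Taking $l=0$ and $\nu'=0$ gives the formula. Taking $l=0$ and $n=1$ then gives the multiplicativity of $\se$.
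\end{proof}

\section{Rigidity and the decomposition at a generic point}\label{s:rigid}

\subsection{Deformations of positive weight}

Let $K$ be a field containing $\C$. We give weight $0$ to $K$, weight $1$ to $\hbar$, and weight $c_1(Y)\cdot\beta$ to $Q^\beta$. Elements and endomorphisms of $H$ are weighted by $\deg$. Let $\tau$ consist of finitely many $H$-valued variables, in which the coordinate of $\phi_a$ has weight $1-\deg\phi_a$. The differential of a coordinate has the weight of that coordinate, while $d\hbar/\hbar$ and $dQ/Q$ have weight $0$. We say that a series has weight $>k$ if all its terms do.

Let $t$ be one of the $H$-valued variables. Then $t$ has weight $1$, and by the dimension axiom the connection $\nabla^0=t^*\nabla^\chi$ has weight $0$.

\begin{prop}\label{p:rigid}
Let $\nabla$ be a flat connection on $H\otimes K[[\hbar,Q,\tau]]$, in the directions $\partial/\partial\tau$, $\partial_\xi$ and $\hbar\partial_\hbar$, with at most simple poles in $\hbar$. Suppose $\nabla-\nabla^0$ has weight $>0$. Then there are $u\in H\otimes K[[Q,\tau]]$ and an automorphism $\Phi$ without poles such that
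\[
\Phi\nabla\Phi^{-1}=u^*\nabla^\chi,
\]
where $u-t$ has weight $>1$ and $\Phi-1$ has weight $>0$. If the components of $\nabla-\nabla^0$ along $\partial_\xi$ and $\hbar\partial_\hbar$ are $H$-linear at the origin, then so is $\Phi$.
\end{prop}

The proof is a normal form argument of Poincar\'e-Dulac type. The Euler field plays a similar role in the Givental-Teleman reconstruction \cite{Tel}.

\begin{proof}
Let $\cE$ be the vector field which multiplies each monomial in $(\hbar,Q,\tau)$ by its weight. In $\nabla^0_\cE$ the terms in $\hbar^{-1}$ cancel, and we are left with $\nabla^0_\cE=\cE+\mu_Y$. By Cartan's formula, $\nabla^0\iota_\cE+\iota_\cE\nabla^0$ multiplies an $\operatorname{End}(H)$-valued form of weight $k$ by $k$.

We start from $u=t$ and $\Phi=1$. Suppose the lowest term $\Omega$ of $\Phi\nabla\Phi^{-1}-u^*\nabla^\chi$ has weight $k>0$. Both connections are flat with leading part $\nabla^0$, so $\nabla^0\Omega=0$. Hence
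\[
\Omega=\nabla^0\psi,\qquad\text{where}\quad\psi=\frac1k\,\iota_\cE\Omega=\frac1\hbar\psi_{-1}+\psi_+ ,
\]
with $\psi_{-1}$ independent of $\hbar$ and $\psi_+$ regular. Since $\Omega$ has no double pole, $\psi_{-1}$ commutes with every quantum multiplication. So $\psi_{-1}=v\star_t$, where $v=\psi_{-1}(1)$ has weight $k+1$.

Replace $u$ by $u+v$. As $\nabla^\chi$ is flat, this adds $\nabla^0(\hbar^{-1}v\star_t)$ to $u^*\nabla^\chi$, up to terms of higher weight. Replace $\Phi$ by $(1+\psi_+)\Phi$. This subtracts $\nabla^0\psi_+$ from $\Phi\nabla\Phi^{-1}$, again up to higher weight. Together the two changes remove $\Omega$.

Weights lie in $\frac12\Z$, so each coefficient of $u$ and $\Phi$ changes only finitely often. The constant term of $u$ lies in $H^{\ge4}\otimes K$, so $u^*\nabla^\chi$ is defined. The constant term of $\Phi$ is unipotent. Under the last hypothesis, every $\psi$ is $H$-linear at the origin, by induction.
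\end{proof}

\subsection{The two connections at a generic point of the fibre theory}

Let $K$ be an algebraic closure of the fraction field of $\C[[s]]$, and let $\varsigma$ be the substitution of Corollary~\ref{c:Q0}. We substitute
\[
\tau=s+\tau'\ \text{ in }\hMA,\qquad t=\varsigma(s)+t'\ \text{ in }\hMB,
\]
and obtain connections $M_A^K$ and $M_B^K$ over $K$, in the variables $\tau'$ and $t'$.

At $\lambda=0$, Proposition~\ref{p:vertical} identifies the ring $(H^*(X)[[s]],\star_s)$ with $\cO(\Sigma)$. So $(H^*(X)\otimes K,\star_s)$ is semisimple. We use the letter $e$ both for a primitive idempotent and for the corresponding point of $\Sigma(K)$. The idempotent lifts uniquely to an idempotent vector field, because $H^{>0}$ is nilpotent. Lemma~\ref{l:proj} then gives flat summands $M^K_{A,e}$ and $M^K_{B,e}$.

The element $\se_\nu(s)$ has finite order, so it is constant on each $\Sigma_c$. If $e$ lies on $\Sigma_c$, we therefore have
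\begin{equation}\label{e:eigen}
\se_{w(\beta)}(s)\star_se=\chi_c(\beta)\,e .
\end{equation}

\begin{prop}\label{p:blocks}
Let $M$ be $M_A^K$ or $M_B^K$. For each $e\in\Sigma_c(K)$ there are an $H$-valued series $u_e$ and an isomorphism $M_e\cong u_e^*\nabla^{\chi_c}$, flat in all directions including $\hbar$, and $H$-linear at the origin. The class $u_e(0)$ has no component in $H^2$. The series $u_e-u_e(0)$ together form a system of coordinates.
\end{prop}

\begin{proof}[A-model proof]
Using the basis $\sigma_i$, we identify $H^*(\cX)\otimes K$ with $\bigoplus_e(H\otimes K)e$ and give each $e$ weight $0$. Write $\tau'=\sum_et_e\,e$, where the $t_e$ are $H$-valued variables.

The Poincar\'e pairing of $\cX$ is the product pairing up to terms of positive weight. A Gromov-Witten invariant as in Proposition~\ref{p:product} therefore contributes to the connection in the directions of $\tau'$ and $Q$ in weights $\ge\varepsilon$. By that proposition and \eqref{e:eigen}, this part of the connection has weight $\ge0$, and its weight $0$ part is
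\[
\bigoplus_e\,t_e^*\nabla^{\chi_c}.
\]
The recursion in Lemma~\ref{l:proj} uses only operations of weight $\ge0$. So $\Pi_e$ is the projection onto $(H\otimes K)e$, plus terms of positive weight. Hence the sections $\Pi_e(\phi_ae)$ form a basis of $M_e$. In this basis the connection in $\tau'$ and $Q$ is $t_e^*\nabla^{\chi_c}$, plus terms of positive weight.

It remains to consider $\nh$. Let $x_e\in K$ be the eigenvalue on $e$ of the Euler field of $X$ at $s$. The operator $\nh$ has integer weights $\geq-1$, and its part of weight $-1$ on $M_e$ is $-x_e/\hbar$. We add $x_e/\hbar$, which preserves flatness. The weight $0$ part of the connection is now flat as well. It therefore differs from $t_e^*\nabla^{\chi_c}$ by $\Theta\,d\hbar/\hbar$, where $\Theta$ is an endomorphism which is flat in $\tau'$ and $Q$.

We compute $\Theta$ at the origin. There $\Pi_e$ is $H$-linear and, by uniqueness, is induced from the $G$-equivariant theory of $X$. As in \eqref{e:origin}, the matrix of $\nh$ in our basis is
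\[
\mu_Y-\hbar^{-1}c_1(Y)+f,
\]
where $f$ has a simple pole and its coefficients are characteristic classes of $E$. By \eqref{e:H2}, $f$ has no component in $H^2$. Its components in $H^{\ge4}$ have positive weight. Its component in $H^0$ is $-x_e/\hbar+a+O(\hbar)$, where $a$ is the diagonal entry of $\mu_X$ at $e$. This entry is zero, because $\mu_X$ is skew-adjoint and the idempotents are orthogonal. So $\Theta$ vanishes at the origin, and hence everywhere.

Proposition~\ref{p:rigid} now applies and gives a series $u$. We set $u_e=x_e+u$, which restores the term $-x_e/\hbar$. The Jacobian of $(u_e)_e$ at the origin is unipotent.
\end{proof}

\begin{proof}[B-model proof]
Expand forms in Taylor series at the points $e\in\Sigma(K)$. This gives a flat map from $M$ to the direct sum of the Gauss-Manin systems of the formal neighbourhoods of these points. Modulo $(\hbar,Q,t',H^{>0})$ it is the decomposition of the Jacobi ring, so it is an isomorphism. By Lemma~\ref{l:proj} its summands are the $M_e$.

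At $t'=0$ the $H^0$-component of $\bW$ has a non-degenerate critical point at $e$. In Morse coordinates $y_1,\dots,y_N$ we can write
\begin{equation}\label{e:morse}
\bW=x_e+\frac12\sum_jy_j^2+t_e+\bV,\qquad t_e=\sum_it_i'\,p_i(e),\quad x_e\in K .
\end{equation}
The $t_e$ are linear coordinates in $t'$, since the matrix $(p_i(e))$ is invertible. Give the $y_j$ weight $\frac12$. By \eqref{e:H2}, each term of $\bV$ either has a coefficient in $H^{\ge4}\otimes K$, or is the product of some $t'_i$ with a function vanishing at $y=0$. So $\bV$ has weight $>1$.

In $M_e$ we have the relations
\[
[y_jf\,dy]=-[\hbar\,\partial_jf\,dy]-[\partial_j\bV\star f\,dy].
\]
The first term on the right has the same weight as the left side and lower degree in $y$. The second has higher weight. So these relations express any class in the basis $[\phi_a\,dy]$ without lowering weights. In particular $[y_j^2\phi_a\,dy]=-\hbar[\phi_a\,dy]$ up to higher weight, and this cancels the constant $-N/2$ in $\nh$.

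Definition~\ref{d:MB} now shows that, in this basis, the connection is $t_e^*\nabla^{\chi_c}$, plus the scalar $-x_e/\hbar$ in $\nh$, plus terms of positive weight. At the origin the additional terms are $H$-linear. We conclude by Proposition~\ref{p:rigid} as before.
\end{proof}

\section{Proof of the mirror theorem}\label{s:proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $R$ be the value at the origin of the isomorphism of Corollary~\ref{c:Q0}, and let $(\varsigma,\Psi)$ be its extension. By Lemma~\ref{l:extend}, we only have to show that $\Psi$ has no pole. We know this at $Q=0$.

By Lemma~\ref{l:extend}(3) we may substitute $\tau=s+\tau'$ in $\Psi$. The substitution is injective, and the result is the extension of the isomorphism
\[
R_s=\Psi|_{Q=0,\,\tau=s}:M_A^K(0)\longrightarrow M_B^K(0).
\]
So it suffices to find some flat isomorphism between $M_A^K$ and $M_B^K$, without poles, whose value at the origin is $R_s$.

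The map $R_s$ is $H$-linear and commutes with $\nh$. It is the restriction of a flat isomorphism at $Q=0$, so by Lemma~\ref{l:proj} it respects the summands indexed by $e$. Under the isomorphisms of Proposition~\ref{p:blocks}, it therefore acts on the summand $e$ as multiplication by a unit $f_e\in H\otimes K[[\hbar]]$. Let $u_e^A$ and $u_e^B$ be the series given by that proposition. Compatibility with $\nh$ reads
\[
f_e^{-1}(\hbar\partial_\hbar+\deg)f_e=\frac1\hbar\,(1-\deg)\big(u_e^B(0)-u_e^A(0)\big).
\]
The left side has no pole, so both sides vanish. Neither $u_e^A(0)$ nor $u^B_e(0)$ has a component in $H^2$, so they are equal. Also $f_e$ is a constant in $K^*$.

Thus $M_A^K$ and $M_B^K$ are both isomorphic to $\bigoplus_e\nabla^{\chi_c}$, on the formal neighbourhood of the same point. The constants $f_e$ define a flat automorphism of this sum. Composing the three maps gives the required isomorphism.
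\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:decomp}]
In this case Proposition~\ref{p:blocks} holds with $K=\C$ and $s=0$, with the same proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:determined}]
The listed data determine $H^*(\cX)$, $\hMB$ and $R$. So two bundles with the same data have isomorphic connections $\hMA$, by a pair $(\varsigma,\Phi)$ with $\Phi(0)=1$. In the notation of Lemma~\ref{l:extend}, $S'(\varsigma)\Phi=S$. For a Dubrovin connection the recursion defining $S$ gives $S=1+O(\hbar^{-1})$ and $S(1)=1+\tau/\hbar+O(\hbar^{-2})$. Since $\Phi$ has no pole, we get $\Phi=1$, and then $\varsigma=\tau$.
\end{proof}

\subsection*{The case of quadric bundles}

Let $\cX\subset\P(V)$ be the bundle of isotropic lines in an $\mathrm{SO}_{N+2}$-bundle $V$. Then $\XX$ is the canonical mirror of \cite{PRW}, and \eqref{e:W} adds to $\W$ a linear form in the Pl\"ucker coordinates. The class $w$ is the second Stiefel-Whitney class $w_2(V)$.

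The Seidel element of the non-trivial loop in $\mathrm{SO}_{N+2}$ is $q^{-1}$ times the class of a point \cite{CMP}. On the mirror this is the function $p_N/q$, where $p_0=1$. By the lists of critical points in \cite{PRW}, it equals $1$ at the $N$ critical points in Givental's mirror manifold, and $-1$ at the one or two critical points outside it. So the rescaling \eqref{e:chi} is trivial at the former points, and is $Q^\beta\mapsto(-1)^{w_2(V)\cdot\beta}Q^\beta$ at the latter.

\section{The algebraic Gauss-Manin system}\label{s:alg}

\subsection{The case of split bundles}

Let $E$ be split and let $\bW$ be given by \eqref{e:Wsplit}. The logarithm enters Definition~\ref{d:MB} only through the algebraic form $d\log\gamma$ and the regular functions $Q^\beta\gamma^{\delta\cdot\beta}$. Also $w=0$. So the same formulas define a connection on
\[
M_B=(H\otimes\Omega^N(\XX))[\hbar][[Q,t]]\Big/\big(\hbar d+d\bW\star\big)(H\otimes\Omega^{N-1}(\XX))[\hbar][[Q,t]].
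\]

\begin{proof}[Proof of Theorem~\ref{t:split}]
We first check that Theorem~\ref{t:main} holds for the superpotential \eqref{e:Wsplit}. By versality, the unfolding $\W+\langle\lambda,\log\gamma\rangle+\sum t_ip_i$ is isomorphic over $\C[[\lambda]]$ to $\W+\sum(\kappa_i+t_i)p_i$, after an invertible change of $t$. Setting $\lambda=\delta$ gives Corollary~\ref{c:Q0}. The initial value $R$ is now the map of Theorem~\ref{t:chow} itself, evaluated at $\lambda=\delta$.

The shape of $\bW$ was used at only one other point, namely to see that $\bV$ in \eqref{e:morse} has weight $>1$. The term $\bV$ may now have an $H^2$-component at $t'=0$, and we need this component to vanish at $y=0$. Its value there comes from the part of the critical value which is linear in $\lambda$. Critical values do not depend on coordinates, so they are $W$-invariant by Proposition~\ref{p:vertical}. Their linear part is therefore zero.

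By Theorem~\ref{t:chow}, $R$ is an isomorphism $M_A(0)\to M_B(0)$ over $\C[\hbar]$. Lift the image of a basis to $M_B$. The lifts generate $M_B$, by successive approximation in $(Q,t)$. They are independent, because they map to a basis of the completed module. So $M_B$ is free. By Lemma~\ref{l:extend}(4), the coefficients of $\Psi$ are Laurent polynomials in $\hbar$, and we have just seen that they have no pole. Since $\Psi(0)=R$ is invertible over $\C[\hbar]$, the map $\Psi$ is an isomorphism $M_A\to\varsigma^*M_B$.
\end{proof}

\subsection{A bundle for which the completion is necessary}

Let $Y=Gr_2(4)$, with tautological bundle $\mathcal U$, and let $\cX=\P(\mathcal U)$.

\begin{prop}\label{p:nogo}
Let $\check Z$ be any smooth affine variety, and let $\bW=f+\sum_j\xi_j\log g_j$, where $f\in H\otimes\cO(\check Z)$, $\xi_j\in H^2(Y)$ and $g_j\in\cO(\check Z)^*$. There is no isomorphism over $\C[\hbar^{\pm1}]$ between $M_A(0)$ and the algebraic Gauss-Manin system of $\bW$ at $Q=0$ which commutes with $\nh$ and the $\nabla_\xi$.
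\end{prop}

\begin{proof}
At $Q=0$ the operator $\hbar\nabla_\xi$ is multiplication by $\xi$. So an isomorphism would descend to the quotients by $H^2(Y)$. We have $H/(H^2)=\C[c_2]/(c_2^2)$, where $c_2=c_2(\mathcal U)$.

On the $B$-side the superpotential becomes $f_0+f_1c_2$, and multiplication by $1+f_1c_2/\hbar$ removes the second term. The quotient is thus a direct sum of two connections of equal rank.

On the $A$-side the quotient has basis $1,h,c_2,c_2h$, where $h=c_1(T_{\cX/Y})$ and $h^2=-4c_2$. After the gauge transformation $\hbar^{\mu_\cX}$, the connection $\nh$ has a logarithmic pole at $\hbar=\infty$. Its residue there is, up to sign, the cup product with $h$. Since $h^3\neq0$, the monodromy is a single Jordan block of size $4$. So this quotient is indecomposable.
\end{proof}

\end{document}
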